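\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\U}{\mathbb U}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\bl}{\mathrm B}
\newcommand{\rd}{\mathrm R}
\newcommand{\bX}{\mathbf X}
\newcommand{\one}{\mathbf 1}
\newcommand{\Dev}{\operatorname{Dev}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Competitive Erosion has Logarithmic Fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
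In \textbf{competitive erosion}, blue and red random walkers leave two sources in turn, and each recolors the first site of the other color that it meets. Ganguly and Peres showed that on a smooth planar domain, with sources spread over small discs, the stationary interface is close to a hyperbolic geodesic. We prove this for point sources, as Propp predicted, and find the exact order of the error. At mesh $1/n$, the largest distance from the geodesic to a site of the wrong color is of order $\log n$ lattice spacings with high probability. For $C\log n\le r\le cn$, it exceeds $r$ with probability $\exp(-\Theta(r^2/\log n))$. We also prove an $L^1$ bound that holds on every finite graph.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{The erosion dynamics}

Competitive erosion is Propp's model of an interface held in place by two opposing pressures. It is specified by a finite connected graph with vertex set $V$, two probability measures $\mu_\bl,\mu_\rd$ on $V$, and an integer $1\le k<|V|$. The state is a set $S_t$ of $k$ blue vertices, the others being red, and one step is
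\[
S_{t+1/2}=S_t\cup\{X_t\},\qquad S_{t+1}=S_{t+1/2}\setminus\{Y_t\}.
\]
Here $X_t$ is the point where a simple random walk started from $\mu_\bl$ leaves $S_t$, and $Y_t$ is the point where an independent walk started from $\mu_\rd$ enters $S_{t+1/2}$.

\subsection{Conformal invariance}
Propp predicted that on a planar domain with two point sources on the boundary, the stationary interface converges to a hyperbolic geodesic. Ganguly, Levine, Peres and Propp \cite{GLPP} proved the analogous statement on a cylinder, with an error of $o(n)$ lattice spacings. Ganguly and Peres \cite{GP} treated domains with analytic boundary, for $n$ a power of two and sources uniform on small discs of fixed radius. They showed that a deviation of $\varepsilon n$ lattice spacings has probability at most $e^{-c n}$, provided the discs are small in terms of $\varepsilon$. In \cite[Section 2]{GP} they asked three questions about this theorem: whether it holds for point sources, what the order of the fluctuations is, and where between $e^{-cn}$ and $e^{-Cn^2}$ the true probability lies. We answer all three.

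Fluctuations on the cylinder are the subject of a talk by Nicoletti \cite{Ni}, but we know of no published bound better than $o(n)$, even there. The model on $\Z$ with equal sources behaves quite differently \cite{GLS}.

\subsection{Definitions and the main result}
Let $\U$ be a bounded planar domain whose boundary is a $C^4$ Jordan curve. Fix distinct points $x_\bl,x_\rd\in\partial\U$ and $\alpha\in(0,1)$. Let
\[
\xi+iy:\U\longrightarrow(0,1)\times\R
\]
be the conformal map with $y\to-\infty$ at $x_\bl$ and $y\to+\infty$ at $x_\rd$, normalized so that $\{y<0\}$ has a fraction $\alpha$ of the area of $\U$. The curve $\Gamma=\{y=0\}$ is Propp's geodesic.

The graph $\U_n$ has vertex set $\U\cap\frac1n\Z^2$, and its edges are the lattice edges contained in $\U$. Take $k=\lfloor\alpha|\U_n|\rfloor$. Let $\mu_\bl,\mu_\rd$ be \emph{any} probability measures on $\U_n$ supported within distance $\delta$ of $x_\bl,x_\rd$ respectively, where $\delta$ may depend on $n$. Point sources correspond to $\delta=O(1/n)$. Put
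\[
S_*=\{x\in\U_n:y(x)<0\},\qquad \Dev(S)=n\max_{x\in S\triangle S_*}d(x,\Gamma),
\]
where $d$ is Euclidean distance and an empty maximum is zero.

\begin{thm}[Main result]\label{main}
There are $c,C,n_0>0$, depending only on $\U,x_\bl,x_\rd,\alpha$, such that the following hold for all $n\ge n_0$ and every stationary distribution $\pi_n$ of competitive erosion on $\U_n$.
\begin{itemize}
\item[i.] For all $r\ge C(\log n+n\delta)$,
\[
\pi_n(\Dev>r)\le\exp(-cr^2/\log n).
\]
\item[ii.] If $n\delta\le\log n$, then for all $\log n\le r\le cn$,
\[
\pi_n(\Dev>r)\ge\exp(-Cr^2/\log n).
\]
\item[iii.] If $n\delta\le\log n$, then $\pi_n(c\log n\le\Dev\le C\log n)\ge1-n^{-c}$.
\end{itemize}
\end{thm}

Part i.\ with $r=\varepsilon n$ contains the main theorem of \cite{GP}, with the exponent $n$ improved to $n^2/\log n$. For point sources it proves Propp's prediction, and parts ii.\ and iii.\ show that it is optimal up to constants.

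\subsubsection{Statistical version of Theorem \ref{main}}
On any finite connected graph put $\cL f(x)=\sum_{x'\sim x}(f(x)-f(x'))$. The \emph{Green function} $g$ is the solution, unique up to an additive constant, of
\[
\cL g=\mu_\rd-\mu_\bl .
\]
The level set heuristic of \cite{GLPP} says that the blue region should be close to a sublevel set of $g$. In an $L^1$ sense this needs no geometric hypothesis.

\begin{thm}\label{stat}
On a finite connected graph, let $S^\circ$ be a set of $k$ vertices such that $g\le a$ on $S^\circ$ and $g\ge a$ off $S^\circ$, for some $a$. Under every stationary distribution,
\[
\E\sum_{x\in S\triangle S^\circ}|g(x)-a|\le\frac12\max_{x,x'}R_{\rm eff}(x,x'),
\]
where $R_{\rm eff}$ is effective resistance.
\end{thm}

For example, take $(\Z/n\Z)^{d-1}\times\{0,\dots,n\}$ with uniform sources on the two ends. The sum of the distances from the wrongly colored sites to the flat interface, divided by $n^{d-1}$, has mean $O(\log n)$ if $d=2$ and $O(1)$ if $d\ge3$.

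\subsection{Comparison with IDLA}
Without red walkers the process is internal DLA. Its planar fluctuations are $O(\log n)$, by work of Jerison, Levine and Sheffield \cite{JLS} and Asselah and Gaudilli\`ere \cite{AG}; see \cite{AG2} for lower bounds and \cite{BSY} for recent results on cylinders. We take three ideas from \cite{JLS}: testing the cluster against a Poisson kernel, bootstrapping a bound on the width, and a multiscale estimate for thin tentacles with exponent $r^2/\log r$.

Two features of IDLA are missing here. First, a harmonic function summed over an IDLA cluster is a martingale, whereas in erosion the pole of a Poisson kernel is always exposed to walkers of one of the two colors. Second, an IDLA cluster is connected and only grows, whereas erosion leaves \emph{dust}, that is, islands of one color inside the other.

\section{Further remarks and open problems}

The constants in Theorem \ref{main} do not match, and we do not show that $\Dev/\log n$ converges. Nor do we identify the scaling limit of the fluctuations. Section \ref{s:drift} derives a linear equation for the interface that suggests a Gaussian limit, as for IDLA \cite{JLS2}. Its error term is shown to be bounded on average, and a central limit theorem would need it to average out. The mixing time and the case of rough domains also remain open.

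\section{Main ideas and organization of the article}

Suppose that the interface has stayed for a long time in a band of $K\ge C\log n$ lattice spacings around $\Gamma$. We show that it then lies in a band of width $(1-c)K$, except with probability $n^Ce^{-cK^2/\log n}$. Iterating gives part i. There are two steps.

The first concerns local averages of the height of the interface. They satisfy an approximate linear equation driven by the Dirichlet-to-Neumann operator. The error is a difference of two terms, one for each color, both essentially nonnegative by a local form of Rayleigh's monotonicity principle. Their \emph{sum} is the drift of a local version of the weight function of \cite{GLPP,GP}, so it telescopes in time. The error therefore costs a bounded number of lattice spacings per dyadic scale, as does the noise.

The second step passes from averages to single sites. A small average height lowers the blue pressure. A deterministic inequality then says that, near the edge of the band, red walkers arrive faster than blue ones by a fixed factor. Every red arrival undoes a blue one, so the number of arrivals decays geometrically with height.

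Section \ref{s:stat} proves Theorem \ref{stat}, and Section \ref{s:green} collects potential theory. Section \ref{s:upper} deduces part i.\ from two propositions, which are proved in Sections \ref{s:drift}--\ref{s:dust}. Section \ref{s:lower} proves the lower bounds.

\subsection{Notation and conventions}
The chain is always stationary, and $n$ is large. We write
\[
h=1/n,\quad \kappa_0=\delta+h\log n,\quad H(S)=\max_{x\in S\triangle S_*}|y(x)|,\quad q(\kappa)=\pi_n(H>\kappa),\quad K=n\kappa .
\]
Constants $c,C$ may change from line to line. We may assume that $\delta$ is smaller than any given constant, since otherwise part i.\ is trivial for large $C$.

By the Kellogg--Warschawski theorem \cite[Theorem 3.6]{Po}, $(\xi,y)$ is a bi-Lipschitz $C^3$ chart up to the boundary on each set $\{|y|\le M\}$, and $e^{\pm\pi(y-i\xi)}$ are such charts at $x_\bl$ and $x_\rd$. In particular $cn\min(H,1)\le\Dev\le CnH$. A coordinate rectangle in $\{|y|\le M\}$ with sides $a,b\ge Ch$ contains $\asymp abn^2$ vertices. As $\partial\U$ is almost flat at small scales, two vertices at distance $s$ are joined by a path of $O(ns)$ edges. A function of $\xi$ or $y$ is also regarded as a function on $\U_n$.

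Measures on $V$ are identified with functions, and $\ip f{f'}=\sum_xf(x)f'(x)$. Orient each edge $e=(x,x')$ arbitrarily, and put $\nabla_ef=f(x')-f(x)$ and $\cE(f,f')=\sum_e\nabla_ef\,\nabla_ef'=\ip f{\cL f'}$. Expanding the square gives
\begin{equation}\label{cacc}
\ip{\zeta^2f}{\cL f}=\cE(\zeta f,\zeta f)-\sum_{e=(x,x')}f(x)f(x')(\nabla_e\zeta)^2 .
\end{equation}

For $A\subsetneq V$ and a source $\mu$, the \emph{stopped Green function} $w(x)$ is the expected number of visits to $x$ before leaving $A$, divided by the degree of $x$. It increases with $A$, vanishes off $A$, and satisfies $\cL w=\mu-\nu$, where $\nu$ is the exit distribution. Let $(w_t^\bl,\nu_t^\bl)$ be this pair for $(S_t,\mu_\bl)$, and let $(w_t^\rd,\nu_t^\rd)$ be the pair for $(V\setminus S_{t+1/2},\mu_\rd)$. Then $\nu^\bl_t,\nu_t^\rd$ are the conditional laws of $X_t,Y_t$, and
\begin{equation}\label{basic}
w_t^\bl=0\text{ off }S_t,\qquad w_t^\rd=0\text{ on }S_t,\qquad \cL(w_t^\bl-w_t^\rd+g)=\nu_t^\rd-\nu_t^\bl .
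\end{equation}
We often argue only for blue. For red one changes the signs of $y$ and $g$ and uses $V\setminus S_{t+1/2}\subset V\setminus S_t$.

Martingales are indexed by half steps. Freedman's inequality \cite{Fr} says that a martingale started at $0$, with increments bounded by $b$ and total conditional variance at most $\sigma^2$, exceeds $a$ with probability at most $\exp(-a^2/(2\sigma^2+2ab))$. When a variance bound requires $H(S_t)\le\kappa$, the increments at step $t$ are understood to be multiplied by the indicator of that event.

\section{Proof of Theorem \ref{stat}}\label{s:stat}

We use the $H^{-1}$ norm, which is classical for Stefan problems \cite{Br}. Let $\rho_t=\one_{S_t}-\one_{S^\circ}$. It has sum zero, so $\rho_t=\cL f_t$ for some $f_t$, and
\[
\ip{\rho_1}{f_1}-\ip{\rho_0}{f_0}=2\bigl(f_0(X_0)-f_0(Y_0)\bigr)+R_{\rm eff}(X_0,Y_0).
\]
The left side has mean zero. By \eqref{basic},
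\[
\E\ip{\rho_0}{w_0^\bl-w_0^\rd+g-a}=\tfrac12\E R_{\rm eff}(X_0,Y_0).
\]
On $S_0\setminus S^\circ$ we have $w_0^\rd=0$ and $g\ge a$. On $S^\circ\setminus S_0$ we have $w_0^\bl=0$ and $g\le a$. So each $x\in S_0\triangle S^\circ$ contributes at least $|g(x)-a|$ to the inner product. \qed

\section{Properties of the Green function}\label{s:green}

The first three lemmas are proved in Appendix \ref{app}.

\begin{lem}\label{rw}
Random walk on $\U_n$ has the following properties.
\begin{itemize}
\item[i.] If $R\ge1$ and $|A|\le cR^2$, the walk travels graph distance $R$ without leaving $A$ with probability at most $1/2$.
\item[ii.] Fix $M\ge1$. Let $C(M)h\le\kappa\le M$ and $Q=\{|\xi-\xi_0|\le M\kappa,\ -\kappa\le y\le\kappa/2\}$. If $F\subset Q$ has at least $K^2/M$ vertices, then from any vertex of $Q$ the walk hits $F$ before $\{y>3\kappa/4\}$ with probability at least $c(M)$.
\item[iii.] If $|S|=k$, the stopped Green functions of $(S,\mu_\bl)$ and $(V\setminus S,\mu_\rd)$ are at most $C$ on $\{|y|\le1\}$.
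\end{itemize}
\end{lem}

\begin{lem}\label{lip}
If $r\ge2h$, and $f$ is harmonic with oscillation at most $1$ on $\U_n\cap B(x,r)$, then $|\nabla_ef|\le Ch/r$ for the edges $e$ at $x$. If $\cL\psi=\one_a-\one_b$, then $|\nabla_e\psi|\le Ch/(h+d(e,\{a,b\}))$ for every edge $e$.
\end{lem}

Let $\partial E$ be the set of edges within $Ch$ of $\partial\U$, and let $\|\cdot\|_e$ be the supremum over the $Ch$-neighborhood of $e$ in $\U$. For $f$ on $\U_n$ and $z\in\U$, let $\hat f(z)$ be the value of $f$ at the vertex nearest to $z$.

\begin{lem}\label{parts}
Let $\bX$ be a $C^2$ vector field on $\overline\U$, tangent to $\partial\U$, and let $\bX_e$ be its line integral along $e$. For every $f$,
\[
\Bigl|\sum_e\bX_e\nabla_ef+\int_\U\hat f\dv\bX\Bigr|\le Ch^3\sum_e\|D^2\bX\|_e|\nabla_ef|+Ch\sum_{e\in\partial E}\|\bX\|_e|\nabla_ef| .
\]
\end{lem}

\begin{lem}\label{green}
We have $\sum_e|\nabla_eg|\le Cn$ and $\sum_{\partial E}|\nabla_eg|\le C\log n$. The additive constant in $g$ can be chosen so that for each fixed $M\ge1$, with $C=C(M)$,
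\[
|g-y|\le C\kappa_0\ \text{ and }\ |\nabla_eg|\le Ch\quad\text{on }\{|y|\le M\},\qquad \pm g\ge M-C\kappa_0\quad\text{on }\{\pm y\ge M\}.
\]
\end{lem}

\begin{proof}
The gradient bounds follow by averaging Lemma \ref{lip} over the sources. Let $\tilde y=\chi(y)$, where $\chi$ is odd and $\chi'$ falls smoothly from $1$ to $0$ as $|y|$ goes from $\frac1\pi\log n$ to $\frac1\pi\log n+1$. Then $\nabla\tilde y$ is tangent to $\partial\U$, and $|D^j\tilde y|\le C(h+d(\cdot,\{x_\bl,x_\rd\}))^{-j}$ for $1\le j\le3$. Also $\Delta\tilde y\,dz=\chi''(y)\,d\xi\,dy$ is a probability measure within $Ch$ of $x_\bl$ minus one within $Ch$ of $x_\rd$.

Take $a,b\in\{|y|\le M\}$ and $\cL\psi=\one_a-\one_b$. Lemmas \ref{parts} and \ref{lip} give
\[
y(a)-y(b)=\cE(\tilde y,\psi)=-\int\hat\psi\,\Delta\tilde y+O(h\log n)=\ip\psi{\mu_\rd-\mu_\bl}+O(\kappa_0),
\]
and $\ip\psi{\mu_\rd-\mu_\bl}=g(a)-g(b)$. The last claim follows from the maximum principle.
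\end{proof}

\section{Proof of Theorem \ref{main} i.}\label{s:upper}

Let $w,w'$ be the stopped Green functions of $(S,\mu_\bl)$ and $(V\setminus S,\mu_\rd)$. Define the \emph{pressure}
\[
\Pi(S)=\max\Bigl\{\max_{g\le0}(w+g),\ \max_{g\ge0}(w'-g)\Bigr\}.
\]
The function $w+g$ is subharmonic on $\{g\le0\}$, and the outer boundary of this set lies in $\{|y|\le C\kappa_0\}$. So Lemma \ref{rw} iii.\ gives a constant $a_*\ge1$ with $\Pi\le a_*$ for all configurations. From now on we use Lemma \ref{green} with $M=5a_*$.

Let $\Lambda$ be the operator on $L^2[0,1]$ that multiplies $\cos\pi j\xi$ by $\pi j$. The kernel of $P_\ell=e^{-\ell\Lambda}$ is the reflected Poisson kernel
\[
P_\ell(\xi_0,\xi)=\sum_{\xi'\in\pm\xi_0+2\Z}p_\ell(\xi-\xi'),\qquad p_\ell(\xi)=\frac{\ell}{\pi(\ell^2+\xi^2)},
\]
where the images $\xi'$ are counted with multiplicity. For bounded $\ell$ it is comparable to $\ell(\ell+|\xi-\xi_0|)^{-2}$, and its derivatives of order $j\ge1$ in $(\ell,\xi)$ are $O((\ell+|\xi-\xi_0|)^{-1-j})$. Put
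\[
Z(f)=h^2\ip{\one_S-\one_{S_*}}f,
\]
and write $Z_t$ when $S=S_t$. Thus $Z(P_\ell(\xi_0,\cdot))$ is an average, at scale $\ell$, of the height of the interface. The two steps of the proof are the following propositions.

\begin{prop}\label{averages}
For every $\theta>0$ there are $\beta,C,c>0$ such that for $C\kappa_0\le\kappa\le c$,
\[
\pi_n\Bigl(\sup_{\xi_0}|Z(P_{\beta\kappa}(\xi_0,\cdot))|>\theta\kappa\Bigr)\le n^C\bigl(q(\kappa)+e^{-cK^2/\log n}\bigr).
\]
\end{prop}

\begin{prop}\label{dust}
For every $\theta\in(0,1]$ there are $C,c>0$ such that for $C\kappa_0\le\kappa\le2a_*$,
\[
q((1+\theta)\kappa)\le n^C\bigl(\pi_n(\Pi>\kappa)+e^{-cK^2/\log n}\bigr).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} i.]
We claim that for some $c_0>0$ and all $C\kappa_0\le\kappa\le2a_*$,
\begin{equation}\label{drop}
\pi_n(\Pi>(1-c_0)\kappa)\le n^C\bigl(q(\kappa)+e^{-cK^2/\log n}\bigr).
\end{equation}
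Suppose that $H(S)\le\kappa$. We first show that, for a suitable constant $M$, every rectangle $Q$ in Lemma \ref{rw} ii.\ contains at least $K^2/M$ red sites. If $\kappa$ is bounded below by a constant, this holds because $\{y\le\kappa/2\}$ has at least $k+cn^2$ vertices. For smaller $\kappa$ we may assume, by Proposition \ref{averages}, that $|Z(\phi)|\le\theta\kappa$ for all $\phi=P_{\beta\kappa}(\xi_0,\cdot)$. Then
\[
h^2\sum_{x\notin S,\ y\le\kappa/2}\phi\ \ge\ h^2\sum_{0\le y\le\kappa/2}\phi-Z(\phi)\ \ge\ (c_1-\theta)\kappa ,
\]
where $c_1$ does not depend on $\beta$. Take $\theta=c_1/2$. The sites with $|\xi-\xi_0|>M\kappa$ contribute at most $C\kappa\beta/M$ to the left side, and $\phi\le C/(\beta\kappa)$. This gives the required number of red sites when $M$ is large.

Since $S$ avoids the red source, $w+g$ is harmonic on $S$ and equals $g$ off $S$. Hence $(w+g)(x)$ is the mean of $g$ at the point where a walk from $x$ leaves $S$. That point always has $y\le\kappa+Ch$. If $|y(x)|\le C\kappa_0$, then by Lemma \ref{rw} ii.\ it has $y\le3\kappa/4$ with probability at least $c$. So $(w+g)(x)\le(1-c)\kappa+C\kappa_0$, and the maximum principle extends this bound to $\{g\le0\}$. The same argument applies to red, proving \eqref{drop}.

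Proposition \ref{dust}, the bound $\Pi\le a_*$ and \eqref{drop} now give
\[
q(2a_*)\le n^Ce^{-cn^2/\log n},\qquad q((1-c_0^2)\kappa)\le n^C\bigl(q(\kappa)+e^{-cK^2/\log n}\bigr).
\]
Iterating and using the monotonicity of $q$, we obtain for $C'\kappa_0\le\kappa\le1$, with $C'$ large,
\[
q(\kappa)\le\sum_{j\ge0}n^{C(j+1)}\exp\bigl(-c(1+c_0^2j)K^2/\log n\bigr)\le e^{-c'K^2/\log n}.
\]
Since $\Dev\le Cn\min(H,1)$, part i.\ follows.
\end{proof}

\section{The drift of the interface}\label{s:drift}

Let $v(\xi)$ be the value of $|\nabla y|^2$ at the point with coordinates $(\xi,0)$. It is positive and Lipschitz on $[0,1]$. Throughout this section $C\kappa_0\le\kappa$ and $10\kappa\le\ell\le1$.

\begin{lem}\label{drift}
Suppose that $H(S_t)\le\kappa$, and let $\phi=P_\ell(\xi_0,\cdot)$.
\begin{itemize}
\item[i.] Both $\nu_t^\bl$ and $\nu_t^\rd$ give mass at most $C\ell$ to $\{|\xi-\xi_0|\le\ell\}$.
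\item[ii.] Both $\ip{\phi+y\Lambda\phi}{\nu_t^\bl}$ and $\ip{\phi-y\Lambda\phi}{\nu_t^\rd}$ equal
\[
1+O\Bigl(\frac h{\ell+\xi_0(1-\xi_0)}+\frac{\kappa^2}{\ell^2}+\kappa_0\Bigr).
\]
\item[iii.] Both $Z_t(v\phi)-\ip{y\phi}{\nu_t^\bl}$ and $\ip{y\phi}{\nu_t^\rd}-Z_t(v\phi)$ are at least $-C(h+\kappa^2/\ell)$.
\end{itemize}
\end{lem}

By part i., $\ip f{\nu_t^\bl+\nu_t^\rd}\le C\int_0^1f$ for every $f(\xi)\ge0$ that varies by a bounded factor on intervals of length $\ell$. We use this freely.

\begin{proof}
To cover both colors, let $(w,\nu)$ belong to $(A,\mu_\bl)$ for any set $A$ with $\{y<-2\kappa\}\subset A\subset S_t$. Then $\nu$ is supported in $\{|y|\le3\kappa\}$. The function $w+g$ is harmonic on $A$ with boundary values $O(\kappa)$. Therefore
\begin{equation}\label{flat}
|w+g|\le C\kappa\ \text{ on }A,\qquad w=\max(-y,0)+O(\kappa)\ \text{ on }\{|y|\le5\}.
\end{equation}
By Lemma \ref{lip} in balls of radius $c\kappa$, and by \eqref{flat},
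\begin{equation}\label{gradw}
|\nabla_ew|\le|\nabla_eg|+Ch\ \text{ where }y\le-4\kappa,\qquad|\nabla_ew|\le C\kappa\ \text{ on the other edges}.
\end{equation}

\emph{Part i.} Let $Q_r=\{|\xi-\xi_0|\le r,\ |y|\le r\}$, where $\kappa\le r\le2$. Apply \eqref{cacc} to $f=r+w$ and a cutoff $\zeta$ that equals $1$ near $Q_r$, vanishes off $Q_{2r}$, and has bounded energy. The left side is $-r\ip{\zeta^2}\nu$, and $f\le Cr$ near $Q_{2r}$. Hence $\nu(Q_r)\le Cr$ and $\sum_{Q_r}(\nabla_ew)^2\le Cr^2$. This proves part i. By Cauchy--Schwarz we also get
\begin{equation}\label{tv}
\sum_{e\text{ meeting }Q_r}|\nabla_ew|\le Cr^2/h .
\end{equation}

\emph{Part ii.} The function $\Phi=P_{\ell-y}(\xi_0,\xi)$ is harmonic on $\{y\le\ell/2\}$, with gradient tangent to $\partial\U$. It is the real part of a power series in $e^{\pi(y-i\xi)}$ with constant term $1$. So it has three bounded derivatives on $\{y\le-1\}$, and $\ip\Phi{\mu_\bl}=1+O(\delta)$. On $\{-2\le y\le\ell/2\}$ we have $|D^j\Phi|\le C(\ell+|\xi-\xi_0|+|y|)^{-1-j}$.

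Now $\ip\Phi\nu=\ip\Phi{\mu_\bl}-\cE(\Phi,w)$. We bound the last term by Lemma \ref{parts}, after cutting off $\Phi$ in $\{y>\ell/2\}$, where $w=0$. The integral there vanishes. By \eqref{tv} at dyadic scales, and by \eqref{gradw} and Lemma \ref{green} on $\{y\le-1\}$, the first error sum is $O(h^2/\ell^2)$. By \eqref{gradw}, the edges of $\partial E$ contribute
\begin{itemize}
\item $O(\kappa^2/\ell^2)$ from $\{|y|\le4\kappa\}$, where there are $O(\kappa/h)$ of them;
\item $O(h/(\ell+\xi_0(1-\xi_0)))$ from $\{-1\le y\le-4\kappa\}$;
\item $O(h\log n)$ from $\{y\le-1\}$.
\end{itemize}
Finally, $\Phi=\phi+y\Lambda\phi+O(\kappa^2(\ell+|\xi-\xi_0|)^{-3})$ on the support of $\nu$. The remainder has $\nu$-integral $O(\kappa^2/\ell^2)$.

\emph{Part iii.} Let $\eta=\phi(\xi)\zeta(y/\ell)$, where $\zeta\ge0$ is smooth, supported in $(-1,1)$, and equal to $1$ on $[-\frac12,\frac12]$. Then $|D^j\eta|\le C\ell^{-j}\phi$. Let $\bar\eta_e$ be the mean of $\eta$ at the two ends of $e$. Since $w=0$ on the support of $\nu$,
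\[
\ip{y\phi}\nu=\ip{\eta(y+w)}\nu=-\cE(\eta y,w)-\tfrac12\cE(\eta,w^2)-\sum_e\bar\eta_e(\nabla_ew)^2 .
\]
On edges inside $A$ we use $-(\nabla_ew)^2\le2\nabla_ey\nabla_ew+(\nabla_ey)^2$. On edges leaving $A$ we use $-(\nabla_ew)^2\le2\nabla_ey\nabla_ew+Ch|\nabla_ew|$. The sum of $\bar\eta_e|\nabla_ew|$ over the latter edges is at most $C\ip\phi\nu\le C$. Thus
\begin{equation}\label{ray}
\ip{y\phi}\nu\le\Bigl[-\cE(\eta y,w)-\tfrac12\cE(\eta,w^2)+2\sum_e\bar\eta_e\nabla_ey\nabla_ew\Bigr]+\sum_{e\subset A}\bar\eta_e(\nabla_ey)^2+Ch .
\end{equation}

By \eqref{tv} and \eqref{gradw}, over the edges near the support of $\eta$ we have
\[
\sum_e\|\phi\|_e|\nabla_ew|\le\frac{C\ell}h,\qquad\sum_{\partial E}\|\phi\|_e|\nabla_ew|\le C\Bigl(1+\frac{\kappa^2}{h\ell}\Bigr),\qquad|\nabla_ew^2|\le C\ell|\nabla_ew| .
\]
Also $\bar\eta_e\nabla_ey=(\eta\nabla y)_e+O(h^2\|\phi\|_e/\ell)$. Apply Lemma \ref{parts} to the fields $\nabla(\eta y)$, $\nabla\eta$ and $\eta\nabla y$. Up to $O(h+\kappa^2/\ell)$, the bracket in \eqref{ray} becomes
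\[
\int_\U\Bigl(\hat w\Delta(\eta y)+\tfrac12\hat w^2\Delta\eta-2\hat w\nabla\eta\cdot\nabla y\Bigr)=\iint\bigl(y\hat w+\tfrac12\hat w^2\bigr)(\eta_{\xi\xi}+\eta_{yy})\,d\xi\,dy .
\]
By \eqref{flat}, $y\hat w+\frac12\hat w^2=-\frac12y^2\one_{y<0}+O(\kappa^2)$. Integrating by parts, the last integral is $-\iint_{y<0}\eta\,d\xi\,dy+O(\kappa^2/\ell)$.

For the remaining sum in \eqref{ray}, give half of each edge to each endpoint and use $A\subset S_t$:
\[
\sum_{e\subset A}\bar\eta_e(\nabla_ey)^2\le h^2\sum_{S_t}\eta|\nabla y|^2+Ch=\iint_{y<0}\eta\,d\xi\,dy+Z_t(v\phi)+O(h+\kappa^2).
\]
Here the sum over $S_*$ is a Riemann sum, and $|\nabla y|^2=v+O(\kappa)$ on $S_t\triangle S_*$. The two integrals of $\eta$ cancel, which proves part iii.
\end{proof}

With $\phi=P_\ell(\xi_0,\cdot)$, define
\[
u_t^\ell(\xi_0)=2Z_t(v\phi)-\ip{y\phi}{\nu_t^\bl+\nu_t^\rd}.
\]
This will be the error in the linear equation. It is $O(\kappa)$ when $H(S_t)\le\kappa$, but it is much smaller on average.

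\begin{lem}\label{error}
Fix $\kappa$ and $\ell$. With probability at least $1-n^C(q(\kappa)+e^{-cK^2})$, we have $H(S_t)\le\kappa$ for all $t\le n^3$, and
\[
h^2\sum_{t\in I}|u_t^\ell(\xi_0)|\le C(h\ell+\kappa^2)
\]
for all $\xi_0$ and all intervals $I\subset[0,n^3)$ of at most $\ell n^2$ steps.
\end{lem}

\begin{proof}
The first assertion is a union bound. The quantity $u_t^\ell(\xi_0)$ is the difference of the two expressions in Lemma \ref{drift} iii. Bounding it by their sum gives
\[
|u_t^\ell(\xi_0)|\le-\ip{y\phi}{\nu_t^\bl-\nu_t^\rd}+C(h+\kappa^2/\ell).
\]
Up to a martingale, $h^2\sum_I\ip{y\phi}{\nu_t^\bl-\nu_t^\rd}$ is the change in $Z_t(y\phi)$ over $I$, and $|Z_t(y\phi)|\le C\kappa^2$. The martingale has increments $O(h^2\kappa/\ell)$ and total conditional variance $O(h^2\kappa^2)$. So it exceeds $\kappa^2$ in absolute value with probability at most $2e^{-cK^2}$. Take a union bound over $I$ and over a net of $\xi_0$ with mesh $n^{-10}$. This suffices because $u^\ell_t$ is $n^2$-Lipschitz.
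\end{proof}

We next run test functions backwards in time. For functions $\phi_0,\dots,\phi_T$ and a time $t\ge T$, write $t_j=t-j-1$. Telescoping gives
\begin{equation}\label{duhamel}
Z_t(\phi_0)-Z_{t-T}(\phi_T)=h\cM+h^2\sum_{j<T}d_j,\qquad d_j=\ip{\phi_j}{\nu_{t_j}^\bl-\nu_{t_j}^\rd}-n^2Z_{t_j}(\phi_{j+1}-\phi_j).
\end{equation}
Here $\cM$ is the martingale obtained by centering and summing the variables $h\phi_j(X_{t_j})$ and $-h\phi_j(Y_{t_j})$.

Our main choice is
\begin{equation}\label{choice}
\phi_j=P_{L_j}(\xi_0,\cdot),\qquad L_j=L_0+2v_0h^2j\le1,
\end{equation}
where $v_0$ is a value of $v$. Then $n^2(\phi_{j+1}-\phi_j)=-2v_0\Lambda\phi_j+O(h^2(L_j+|\xi-\xi_0|)^{-3})$. For $10\kappa\le\ell<L_j$, the semigroup property gives
\[
-\ip{y\Lambda\phi_j}{\nu_{t_j}^\bl+\nu_{t_j}^\rd}=(\Lambda P_{L_j-\ell}u_{t_j}^\ell)(\xi_0)-2Z_{t_j}(v\Lambda\phi_j).
\]
Subtract the two estimates in Lemma \ref{drift} ii., and bound $Z_{t_j}((v-v_0)\Lambda\phi_j)$ using the Lipschitz property of $v$. When $H(S_{t_j})\le\kappa$, we get
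\begin{equation}\label{linear}
d_j=(\Lambda P_{L_j-\ell}u_{t_j}^\ell)(\xi_0)+O\Bigl(\frac h{L_j+\xi_0(1-\xi_0)}+\frac{\kappa^2}{L_j^2}+\kappa\log\frac2{L_j}+\frac{\kappa|v_0-v(\xi_0)|}{L_j}\Bigr).
\end{equation}

\section{Proof of Proposition \ref{averages}}\label{s:avg}

\subsection{Macroscopic test functions}
Call a continuous function $f$ on $[0,1]$ \emph{negligible} if for every $\theta>0$ there are $C,c>0$ such that
\[
\pi_n(|Z(f)|>\theta\kappa)\le n^C\bigl(q(\kappa)+e^{-cK^2}\bigr)\qquad\text{for }C\kappa_0\le\kappa\le c.
\]
We show that every continuous function is negligible. For fixed continuous $f$ and large $n$, Riemann sums give $|Z(f)|\le C\kappa\|f\|_1$ on $\{H\le\kappa\}$, with $C$ independent of $f$. So the negligible functions form a linear space that is closed in $C[0,1]$ for the $L^1$ norm. It contains the constants, since $Z(1)=h^2(k-|S_*|)=O(h)$.

The operator $v\Lambda$, with domain $H^1[0,1]$, is nonnegative and self-adjoint on $L^2(d\xi/v)$. Its resolvent is compact, and its kernel consists of the constants. It therefore suffices to treat an eigenfunction $f$ with eigenvalue $\lambda>0$. Let $\phi$ be a cosine polynomial close to $f$ in $H^1$, and write $\phi=P_1\psi$, where $\psi$ is another cosine polynomial. Integrating Lemma \ref{drift} ii.\ against $\psi$, with $\ell=1$, gives
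\[
\ip\phi{\nu_t^\bl-\nu_t^\rd}=-2Z_t(v\Lambda\phi)+\int_0^1u_t^1\Lambda\psi+O_\phi(\kappa_0+\kappa^2).
\]
Use \eqref{duhamel} with $\phi_j=(1-2\lambda h^2)^j\phi$ and $t=T=\lceil sn^2\rceil$. On the event of Lemma \ref{error},
\[
|Z_T(\phi)|\le C\kappa\bigl(e^{-2\lambda s}\|\phi\|_1+\lambda^{-1}\|v\Lambda\phi-\lambda\phi\|_1\bigr)+C_{\phi,s}(\kappa_0+\kappa^2)+h|\cM| .
\]
The first term is a small multiple of $\kappa$ once $\phi$ is close enough to $f$ and $s$ is large. So is the second, in a suitable range $C\kappa_0\le\kappa\le c$. The martingale $\cM$ has increments $O(h)$ and total conditional variance $O(1)$, so $\PP(|\cM|>\theta K/4)\le2e^{-cK^2}$. Hence $f$ is negligible.

\subsection{Small scales}
Fix a small constant $L_*$ and a large constant $\beta\ge40$. Use \eqref{choice} with $L_0=\beta\kappa$ and $v_0=v(\xi_0)$, choose $T$ with $L_T\in[L_*,2L_*]$, and take $t=n^3$. The functions $\phi_T$ range over a compact subset of $C[0,1]$. By the previous subsection and a finite net, we may assume that $|Z_{t-T}(\phi_T)|\le\theta\kappa/4$.

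In \eqref{linear}, let $\ell$ be the power of two in $(L_j/4,L_j/2]$, and assume the event of Lemma \ref{error} for these $O(\log n)$ values of $\ell$. Each value is used for $O(\ell n^2)$ consecutive steps, during which $|\Lambda P_{L_j-\ell}|\le CP_\ell/\ell$ as kernels. So the first term of \eqref{linear} contributes $O(h+\kappa^2/\ell)$ to $h^2\sum d_j$ for each $\ell$. Adding the other terms,
\[
h^2\sum_{j<T}|d_j|\le C\bigl(h\log n+\kappa/\beta+\kappa L_*\log(1/L_*)\bigr),
\]
with $C$ independent of $\beta$ and $L_*$. This is at most $\theta\kappa/4$ if $\beta$ and $\kappa/\kappa_0$ are large and $L_*$ is small.

The martingale $\cM$ has increments $O(1/K)$ and total conditional variance at most $Ch^2\sum_jL_j^{-1}\le C\log n$. Hence $\PP(|\cM|>\theta K/4)\le2e^{-cK^2/\log n}$. Now \eqref{duhamel} and a union bound over a net of $\xi_0$ with mesh $n^{-10}$ finish the proof. \qed

\section{Proof of Proposition \ref{dust}}\label{s:dust}

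Put $\theta'=\theta/5$ and $a_i=(1+i\theta')\kappa$. We say that $x$ is \emph{above} $b$ if $g(x)>b$. By Lemma \ref{green}, $g$ changes by at most $C_0h$ along any edge on which its range meets $[0,a_4]$, and the red source is above $a_4$.

Let $T=n^9$, and run the chain until time $nT$. At a cost of $n^C\pi_n(\Pi>\kappa)$ in probability, we work on the event that $\Pi(S_t)\le\kappa$ throughout. We show that, outside an event of probability $n^Ce^{-cK^2/\log n}$, there is no blue site above $a_4$ at time $nT$. Together with the same statement for red and Lemma \ref{green}, this proves the proposition.

\subsection{Comparing the two fluxes}
Let $\lambda=1+\theta'/2$. We claim that for all $b\in[a_1,a_2]$ and all $t$,
\begin{equation}\label{flux}
\lambda\,\nu_t^\bl(g>b+C_0h)\le\nu_t^\rd(g>b-C_0h).
\end{equation}
Drop the index $t$ and put $f=\lambda w^\bl-w^\rd+g-b$. On the outer boundary of $\{g>0\}$ we have $w^\bl\le\kappa-g\le2\kappa$, and so $f\le0$. It follows that $\sum_{g>0}\cL f_+\ge0$.

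We bound the summands using Kato's inequality $\cL F_+\le\one_{F>0}\cL F$, which holds for every function $F$, and the relation $w^\bl w^\rd=0$. Let $g(x)>0$.
\begin{itemize}
\item In all cases $\cL f(x)=\nu^\rd(x)-\lambda\nu^\bl(x)$, so $\cL f_+(x)\le\nu^\rd(x)$.
\item If $g(x)>b+C_0h$, then $f_+=\lambda w^\bl+(g-b-w^\rd)_+$ at $x$ and its neighbors. So $\cL f_+(x)\le\nu^\rd(x)-\lambda\nu^\bl(x)$.
\item If $g(x)\le b-C_0h$, then $f_+=(\lambda w^\bl+g-b)_+$ at $x$ and its neighbors. So $\cL f_+(x)\le0$.
\end{itemize}
Summing over $x$ gives \eqref{flux}.

\subsection{Old dust disappears}
Suppose that a site $x$ above $a_1$ stays blue for $T$ consecutive steps. Fix $x'$ with $g(x')\le0$, and solve $\cL\psi=\one_x-\one_{x'}$ with $|\psi|\le Cn^2$. At each of these steps, $w_t^\bl-w_t^\rd+g$ is at least $a_1$ at $x$ and at most $\kappa$ at $x'$. By \eqref{basic}, $\ip\psi{\nu_t^\bl-\nu_t^\rd}\le-\theta'\kappa\le-h$. But $\sum_{S_t}\psi=O(n^4)$, so the martingale part of this sum increases by at least $Th/2$. By Azuma's inequality this has probability at most $e^{-cn^3}$. We may therefore assume that it never happens.

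Let $I_j=[jT,nT)$ for $j\le n-2$, and let $N_j(b)$ be the number of blue walkers of $I_j$ that stop above $b$. For $b\ge a_1$, a site above $b$ that is blue at a time $t\ge(j+1)T$ received that color during $I_j$. Hence:
\begin{equation}\label{renew}
\parbox{0.82\textwidth}{From time $(j+1)T$ to time $nT$ there are never more than $N_j(b)$ blue sites above $b$, and at most $N_j(b)$ red walkers stop above $b$.}
\end{equation}

\subsection{Few walkers go far}
Let $m=c_1K^2/\log n$, where $c_1$ will be chosen small. The other constants in the bounds below do not depend on $c_1$. If $N$ is a sum of adapted indicators and $\bar N$ is its compensator, then $\E\exp(sN-(e^s-1)\bar N)\le1$ for all real $s$. So each of the inequalities
\begin{equation}\label{count}
N\le\lambda^{1/3}\bar N+Cm,\qquad\bar N\le\lambda^{1/3}N+Cm
\end{equation}
fails with probability at most $e^{-m}$. We use them $O(\log n)$ times. By \eqref{flux}, \eqref{renew} and \eqref{count},
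\[
N_{j+1}(b+2C_0h)\le\lambda^{-1/3}N_j(b)+Cm .
\]
Start from $N_0(a_1)\le n^{10}$ and iterate $j_1=O(\log n)$ times. As $K/\log n$ is large, the levels stay below $a_2$, and we obtain $N_{j_1}(a_2)\le Cm$.

Let $N_i^*(b)$ be the number of blue walkers of $I_{j_1+1+i}$ that \emph{visit} a site above $b$, the stopping site included. During $I_{j_1+1}$ there are at most $Cm=o(K^2)$ blue sites above $a_2$. By Lemma \ref{rw} i., a walker that visits a site above $a_3$ then stops above $a_2$ with probability at least $1/2$. Applying \eqref{count} again gives $N_0^*(a_3)\le m_0$, where $m_0\le Cm$ is a deterministic power of two.

\subsection{No thin tentacles}
This step adapts the tentacle estimate in the appendix of \cite{JLS}. Suppose that a slab $\{b<g\le b+sh\}$ between the levels $a_3$ and $a_4$ has at most $m'$ blue sites, where $m'\ge1$. A blue walker that has just passed level $b$ gets above $b+sh$ with probability at most
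\begin{equation}\label{cross}
Ce^{-cs^2/m'} .
\end{equation}
Indeed, this is impossible if $m'<cs$. Otherwise cut the slab into layers of thickness $Rh$, where $R=C_1m'/s$ and $C_1$ is large. We may assume $R\le s$. At least half of the layers contain at most $4R^2/C_1$ blue sites. By Lemma \ref{rw} i., applied on reaching the middle of such a layer, it is crossed with probability at most $1/2$. This gives \eqref{cross}.

Let $m_i=2^{-i}m_0$, and let $J=O(\log K)$ satisfy $m_J=1/2$. Put $b_0=a_3$ and $b_{i+1}=b_i+(s_i+1)h$, where $s_i\ge0$ is the least integer for which $N_{i+1}^*(b_{i+1})\le m_{i+1}$. Then $N_J^*(b_J)=0$. By \eqref{renew}, it remains to bound the probability that $b_J>a_4$.

In that case, truncate the sequence $(s_i)$, decreasing its last term if necessary, so that $\sum(s_i+1)=\lfloor\theta'K\rfloor$. There are at most $K^{J+1}$ such sequences, and each has $\sum s_i^2\ge cK^2/J$. For every $i$ with $s_i\ge1$,
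\begin{equation}\label{tent}
N_i^*(b_i)\le m_i\qquad\text{and}\qquad N_{i+1}^*(b_i+s_ih)>m_i/2 .
\end{equation}

Fix a sequence. For $s_i\ge1$, the \emph{trials} of type $i$ are the first $m_i$ blue walkers of $I_{j_1+2+i}$ to get above $b_i$. A trial succeeds if there are at most $m_i$ blue sites above $b_i$ at that moment and the walker gets above $b_i+s_ih$. By \eqref{renew} and \eqref{tent}, more than $m_i/2$ trials of type $i$ succeed. Each trial is decided before the next begins, and it succeeds with conditional probability at most $\varrho_i=\min(1,Ce^{-cs_i^2/m_i})$. Multiplying by $1/(2\varrho_i)$ at each success and by $1/2$ at each failure gives a nonnegative supermartingale. So the probability for this sequence is at most
\[
\prod_i2^{m_i}\varrho_i^{m_i/2}\le\exp\Bigl(Cm-c\sum_is_i^2\Bigr)\le\exp\bigl(Cm-cK^2/\log K\bigr).
\]
For small $c_1$, the sum over all sequences is at most $e^{-cK^2/\log n}$. \qed

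\section{Proof of Theorem \ref{main} ii.\ and iii.}\label{s:lower}

Assume now that $n\delta\le\log n$. At intermediate scales, we show that the error in the linear equation cannot cancel the noise.

\subsection{The error at intermediate scales}
Let $C\log n\le K\le n^{1/10}$, and put
\[
\ell=n^{-3/4},\quad L_0=n^{-1/2},\quad\sigma=n^{-1/4},\quad J=[\tfrac12,\tfrac12+\sigma],\quad v_0=v(\tfrac12),\quad\tau=2v_0h^2 .
\]
Use \eqref{choice} with $\xi_0\in J$ and any $T$ such that $n^{-2/5}\le L_T\le n^{-1/3}$. Write $\cM_t(\xi_0)$ for the martingale in \eqref{duhamel}, where $t\in I:=[n^2,n^2+\sigma/\tau]\cap\Z$. Let $\cG$ be the event of Lemma \ref{error}.

The $O(\cdot)$ terms of \eqref{linear} contribute $O(hL_T+\kappa^2/L_0+\kappa\sigma\log n)=o(h)$ to \eqref{duhamel}. Also $|Z(\phi_j)|\le C(H+h)$. So on $\cG$,
\begin{equation}\label{rep}
\cM_t(\xi_0)\le Cn\bigl(H(S_t)+H(S_{t-T})\bigr)+|F_t(\xi_0)|+C,\qquad F_t=h\sum_{j<T}\Lambda P_{L_j-\ell}u_{t_j}^\ell .
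\end{equation}

\begin{lem}\label{cz}
On $\cG$ we have $|F_t(\xi_0)|\le C\log n$ and $\avg_{t\in I,\,\xi_0\in J}e^{c|F_t(\xi_0)|}\le C$.
\end{lem}

\begin{proof}
Define $u(\xi,s)=nu^\ell_{\lfloor s/\tau\rfloor}(\xi)$ on $\R^2$, extended evenly and with period $2$ in $\xi$, and by zero for $s\notin[0,\tau n^3)$. Let $\bar u$ be its moving average in $s$ over length $\ell$. Then $|u|\le CK$. Since $\kappa^2\le h\ell$, Lemma \ref{error} gives $|\bar u|\le C$. Put
\[
\omega(\xi,s)=-\partial_sp_{L_0-\ell+s}(\xi)\,\one_{0<s<\tau T}.
\]
Then $2v_0F_t(\xi)$ is a Riemann sum for $(\omega*u)(\xi,\tau t)$. Translating $\omega$ by $a$ in the variable $s$ changes it by $O(|a|/L_0)$ in $L^1$, and $K\ell/L_0=o(1)$. Hence
\[
2v_0F_t(\xi)=(\omega*\bar u)(\xi,s)+o(1)\qquad\text{for }|s-\tau t|\le\tau .
\]
The first claim follows from $\|\omega\|_1\le C\log n$.

The Fourier transform of $\omega$ at $(a,b)$ is $\int_0^{\tau T}|a|e^{-(L_0-\ell+s)|a|-ibs}\,ds$, which has modulus at most $2$. In the strip $0<s<\tau T$ we have $|\omega(z)|\le C|z|^{-2}$ and $|\nabla\omega(z)|\le C|z|^{-3}$. It follows that
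\[
\int_{|z|>2|z'|}|\omega(z-z')-\omega(z)|\,dz\le C\qquad\text{for all }z' :
\]
use the first bound within $|z'|$ of the two edges of the strip, and the second bound elsewhere. The Calder\'on--Zygmund theorem \cite[Theorem 5.3.3]{Gr} says that these two properties imply $\|\omega*f\|_p\le Cp\|f\|_p$ for all $p\ge2$.

Let $Q=J\times[\tau n^2,\tau n^2+\sigma]$, and apply this to $f=\bar u\one_{3Q}$. The rest of $\bar u$ contributes $O(L_T/\sigma)$ on $Q$. Thus $\avg_Q|\omega*\bar u|^p\le(Cp)^p$, and summing the exponential series gives the second claim.
\end{proof}

\subsection{The noise}
We use the second moment method of multiplicative chaos \cite{Ka}. Fix $t\in I$ and $0<\gamma\le n^{1/10}$. Let $W(\xi_0)$ be the product of $e^{\gamma\Delta}/\E(e^{\gamma\Delta}\mid\text{past})$ over the increments $\Delta$ of $\cM_t(\xi_0)$. Then $\E W(\xi_0)=1$.

\begin{lem}\label{chaos}
On $\cG$ we have $W(\xi_0)\le n^{-c_2\gamma^2}e^{\gamma\cM_t(\xi_0)}$ for a constant $c_2>0$. Moreover,
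\[
\E\,W(\xi_0)W(\xi_0')\le\Bigl(\frac{L_T^2+|\xi_0-\xi_0'|^2}{L_0^2+|\xi_0-\xi_0'|^2}\Bigr)^{C\gamma^2}.
\]
\end{lem}

\begin{proof}
Note that $0\le\gamma h\phi_j=o(1)$. Let $\nu$ be either exit distribution at step $t_j$, and suppose $H(S_{t_j})\le\kappa$. By Lemma \ref{drift}, $\ip{\phi_j}\nu=1+o(1)$, and at least half of this comes from $\{|\xi-\xi_0|\le CL_j\}$, which has mass $O(L_j)$. By Cauchy--Schwarz, the variance of $\phi_j$ under $\nu$ is at least $c/L_j$. So the product of the denominators in $W$ is at least $\exp(c\gamma^2h^2\sum_jL_j^{-1})\ge n^{c_2\gamma^2}$.

Let $\phi_j'$ correspond to $\xi_0'$. The functions $e^{\pm\gamma h\phi_j}-1$ and $e^{\pm\gamma h\phi_j'}-1$ have the same sign, so their covariance under $\nu$ is at most
\[
C\gamma^2h^2\ip{\phi_j\phi_j'}\nu\le C\gamma^2h^2P_{2L_j}(\xi_0,\xi_0').
\]
Therefore $\E\,W(\xi_0)W(\xi_0')\le\exp\bigl(C\gamma^2\int_{L_0}^{L_T}L\,dL/(L^2+|\xi_0-\xi_0'|^2)\bigr)$.
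\end{proof}

\begin{proof}[Proof of Theorem \ref{main} iii.]
The upper bound follows from part i. Take $K=C\log n$ with $C$ so large that $\PP(\cG^c)\le1/n$, and let $\gamma$ be a small constant. By Lemma \ref{cz}, some deterministic $t\in I$ has $\E(\one_\cG\avg_Je^{\gamma|F_t|})\le C$. By Lemma \ref{chaos},
\[
\operatorname{Var}\bigl(\avg_JW\bigr)\le\frac2\sigma\int_0^\infty\bigl((1+L_T^2/s^2)^{1/4}-1\bigr)\,ds\le\frac{CL_T}\sigma .
\]
So with probability at least $1-n^{-c}$, the event $\cG$ holds, $\avg_JW\ge1/2$, and $\avg_Je^{\gamma|F_t|}\le n^{c_2\gamma^2/2}$. Then \eqref{rep} and Lemma \ref{chaos} give $n(H(S_t)+H(S_{t-T}))\ge c\log n$.

Let $\mathcal A=\{\Dev<c'\log n\}$, with $c'$ small. We have shown that $\PP(S_0\in\mathcal A,\,S_T\in\mathcal A)\le n^{-c}$ for every admissible $T$. These include $T_1,2T_1,\dots,NT_1$, where $T_1=\lceil n^{-2/5}/\tau\rceil$ and $N=\lfloor n^{1/20}\rfloor$. By stationarity,
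\[
\pi_n(\mathcal A)^2\le\E\Bigl(\frac1N\sum_{i=1}^N\one_{\mathcal A}(S_{iT_1})\Bigr)^2\le\frac1N+n^{-c}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} ii.\ for $r\le n^{1/11}$]
Take $K=Cr$, so that $\pi_n(\Dev>r)\ge q(\kappa)$. On $\cG$, \eqref{rep} and Lemma \ref{cz} give $\cM_t(\xi_0)\le CK$. Let $\gamma=C'K/\log n$ with $C'$ large. Then $W(\xi_0)<1/2$ on $\cG$. By the Paley--Zygmund inequality and Lemmas \ref{chaos} and \ref{error},
\[
\tfrac14n^{-C\gamma^2}\le\PP\bigl(W(\xi_0)\ge\tfrac12\bigr)\le\PP(\cG^c)\le n^C\bigl(q(\kappa)+e^{-cK^2}\bigr).
\]
The left side is $e^{-O(K^2/\log n)}$, which is much larger than $n^Ce^{-cK^2}$. Hence $q(\kappa)\ge e^{-CK^2/\log n}$.
\end{proof}

\subsection{Tapered tentacles}
A tentacle of length $r$ and constant width costs $e^{-Cr^2}$. Halving the width repeatedly gains a logarithm.

\begin{proof}[Proof of Theorem \ref{main} ii.\ for $n^{1/11}\le r\le cn$]
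By part i., with probability at least $1/2$ we start with $\Dev\le C\log n$. Fix two small disjoint balls in $\U$ centered on $\Gamma$. In the first, take lattice coordinates $(i,j)$ with origin next to the center, and with the $i$-axis within $45^\circ$ of $\nabla y$ there. Let $N=\lfloor\frac12\log_2r\rfloor$ and $b=\lceil C_1r/N\rceil$. The \emph{blue corridor} is the union of the blocks
\[
\bigl\{(i,j):\ mb\le i+\lceil C_1\sqrt r\rceil<(m+1)b,\ \ |j|\le2^{N-m}\bigr\},\qquad0\le m<N .
\]
For large $C_1$, its first $\sqrt r$ columns are initially blue, and its last column is on the red side, more than $r$ lattice spacings from $\Gamma$. It fits in the ball because $r\le cn$. Define a red corridor in the second ball in the same way, pointing to the blue side.

Order the sites of each corridor column by column. We require each blue walker to stop at the first red site of its corridor, and each red walker at the first blue site of its corridor. We continue until the end of the first step at which one corridor is completely filled with its own color. At that time, which is at most $Cn^2$, we have $\Dev>r$. No color changes outside the corridors.

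Consider a blue walker whose target lies in block $m$. With probability at least $n^{-C}$ it reaches the entrance of the corridor through blue sites. To see this, chain the bound (H3) of Appendix \ref{app} along $O(\log n)$ balls. Inside the corridor, the walk advances by the current width, while staying in the filled columns and ending near the axis, with probability at least $c$. It comes within one width of the target after $O(b2^{m-N})$ such moves. From there it hits the target before leaving the filled columns with probability at least $n^{-C}$, by the gambler's ruin estimate in a rectangle.

Block $m$ has at most $3b2^{N-m}$ sites. So all the requirements are met with probability at least
\[
\exp\Bigl(-C\sum_{m<N}b2^{N-m}\bigl(b2^{m-N}+\log n\bigr)\Bigr)\ge\exp\bigl(-CNb^2-Cr^{3/2}\log n\bigr)\ge e^{-Cr^2/\log n}.
\]
By stationarity, $Cn^2\pi_n(\Dev>r)\ge e^{-Cr^2/\log n}$, which proves the claim.
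\end{proof}

\appendix
\section{Proofs of some earlier statements}\label{app}

Since $\U$ is bi-Lipschitz equivalent to a square, $\U_n$ is roughly isometric to $\{1,\dots,n\}^2$, uniformly in $n$. Volume doubling and the Poincar\'e inequality are stable under rough isometries \cite{CS}. By Delmotte's theorem \cite{De}, they imply the parabolic Harnack inequality and Gaussian bounds. We use the following standard consequences. Here $\mathsf p_t$ is the density, with respect to the degree measure, of the walk with jump rate $1$, and $\mathsf d$ is graph distance.
\begin{itemize}
\item[(H1)] We have $\mathsf p_t\le C/\min(t,n^2)$ and $\int_0^{\mathsf d(x,x')^2}\mathsf p_t(x,x')\,dt\le C$. The probability of travelling distance $R$ by time $\theta R^2$ tends to $0$ with $\theta$, uniformly in $R\ge1$.
\item[(H2)] The difference $|\mathsf p_t(a,x)-\mathsf p_t(a,x')|$ is at most $Ct^{-1}(\mathsf d(x,x')^2/t)^c$ for $t\le n^2$, and at most $Cn^{-2}e^{-ct/n^2}$ for $t\ge n^2$.
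\item[(H3)] For $1\le R\le Cn$, the walk killed at distance $R$ from $x$ has density at least $cR^{-2}$ at time $R^2$ between any two points within $R/2$ of $x$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{rw}]
For i., we may assume $R\le Cn$. Choose $\theta$ so that the walk travels distance $R$ by time $\theta R^2$ with probability at most $1/4$. At that time it is in $A$ with probability at most $C|A|/(\theta R^2)\le1/4$.

For ii., chain (H3) along a bounded number of balls of radius $cK$. The walk killed on entering $\{y>3\kappa/4\}$ then has density at least $cK^{-2}$ on all of $Q$ at a fixed time.

For iii., the stopped Green function is the time integral of the killed density. Times up to $n^2$ contribute $O(1)$, by (H1). Each color occupies at least $cn^2$ sites, so by (H1) and (H3) the killed density is at most $Cn^{-2}e^{-ct/n^2}$ afterwards.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lip}]
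We use standard estimates on $\Z^2$; see \cite[Chapter 6]{LL}. We may assume that $r$ is small and $r/h$ is large. If $d(x,\partial\U)\ge r/20$, the first claim is the interior gradient estimate.

Otherwise, extend $\nabla f$ by zero to the lattice edges missing from $\U_n$. This flow is divergence free in $B(x,r)$. So in $B(x,r/2)$ it is the rotated gradient of a function $f^*$ on the lattice squares. The function $f^*$ is harmonic at squares contained in $\U$. It does not change across an edge that meets $\U^c$, and $\U^c\cap B(x,r/2)$ is connected. We may thus take $f^*=0$ on all the other squares, which make up a fixed fraction of the ball. In particular $|f^*|$ is subharmonic.

By \eqref{cacc}, $f$ has bounded energy in $B(x,r/2)$, and hence so does $f^*$. The Poincar\'e and mean value inequalities give $|f^*|\le C$ in $B(x,r/4)$. Each boundary point has an exterior tangent disc of radius $cr$. A walk started at distance $s$ from that disc travels distance $r/8$ before hitting it with probability $O((s+h)/r)$. Therefore $|f^*|\le C(d(\cdot,\partial\U)+h)/r$ in $B(x,r/8)$. This proves the claim if $d(x,\partial\U)=O(h)$. If not, apply the interior gradient estimate to $f^*$ in the ball of radius $d(x,\partial\U)/2$ about $x$.

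For the second claim, let $R$ be the graph distance from $e$ to $\{a,b\}$. A unit current is at most $1$ on every edge, so we may assume that $R$ is large. Up to a constant, $\psi=\int_0^\infty(\mathsf p_t(a,\cdot)-\mathsf p_t(b,\cdot))\,dt$. By (H1) for $t\le R^2$ and (H2) for $t\ge R^2$, its oscillation within graph distance $R/2$ of $e$ is bounded. Now apply the first claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{parts}]
Apply the divergence theorem in each Voronoi cell of $\U_n$ in $\U$. There is no flux through $\partial\U$, so
\[
\int_\U\hat f\dv\bX=-\sum(f(x')-f(x))\Phi_{xx'},
\]
where the sum is over pairs of adjacent cells and $\Phi_{xx'}$ is the flux of $\bX$ from the cell of $x$ to that of $x'$. Away from $\partial\U$, such a pair is an edge $e$, and the common side has the same length and midpoint as $e$. The midpoint rule then gives $\Phi_{xx'}=\bX_e+O(h^3\|D^2\bX\|_e)$. Within $O(h)$ of $\partial\U$, both $\Phi_{xx'}$ and $\bX_e$ are $O(h\|\bX\|_e)$, and the centers of adjacent cells are joined by a bounded number of edges of $\partial E$.
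\end{proof}

\end{document}
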